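# Uniqueness of finite-energy flows of three-dimensional power-law fluids for every p > 11/5

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of the space-periodic three-dimensional Ladyzhenskaya model are unique for all square-integrable initial data whenever the power-law index satisfies $p>11/5$. This is the whole energy-subcritical range. For such data uniqueness was known for $p\ge 5/2$. The proof uses local monotonicity with a weight that the energy does not control. The main new estimate shows that the strain of solutions of the stationary three-dimensional $p$-Stokes system is bounded for $2\le p\le 2.36$.

## 1. Introduction

On $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ consider
$$
\partial_tu+(u\cdot\nabla)u-\operatorname{div}S(Du)+\nabla\pi=0,\qquad \operatorname{div}u=0,\qquad u(0)=u_0, \tag{1.1}
$$
where $Du=\frac12(\nabla u+\nabla u^T)$ and $S(A)=a(|A|)A$. We assume that $p\ge2$ and that $a$ is locally Lipschitz on $(0,\infty)$, with
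$$
0\le sa'(s)\le(p-2)a(s)\ \text{ a.e.},\qquad c_0s^{p-2}\le a(s)\le c_1(1+s)^{p-2} \tag{1.2}
$$
for some $c_0,c_1>0$. Put $a_0=a(0)=a(0+)$, and call the law *nondegenerate* if $a_0>0$. The standard viscosities
$$
\nu_0+\nu_1s^{p-2},\qquad(\nu_0+\nu_1s)^{p-2},\qquad(\nu_0+\nu_1s^2)^{(p-2)/2}\qquad(\nu_0\ge0,\ \nu_1>0)
$$
satisfy (1.2).

Let $H$ and $V_p$ be the spaces of divergence-free, mean-zero fields in $L^2$ and $W^{1,p}$. A *weak solution* on $[0,T]$ is a distributional solution of the Cauchy problem (1.1) in $L^\infty(0,T;H)\cap L^p(0,T;V_p)$.

### Previous results

For $p\ge11/5$, weak solutions exist for every $u_0\in H$ and satisfy the energy equality. For nondegenerate laws they are unique if $p\ge5/2$. These results go back to Ladyzhenskaya [11] and Lions [12]; see also [14, Chapter 5]. The threshold $5/2$ reappears in the stochastic theory [2, 17].

For $11/5\le p<5/2$ and nondegenerate laws, uniqueness is known for more regular data: $u_0\in W^{1,2}$ in the periodic case [14], and $u_0\in W^{1,p}$ with Dirichlet conditions, by Bulíček, Kaplický and Pražák [4], following [3]. As noted in [4], uniqueness in the natural energy class has remained open in general.

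The exponent $11/5$ is critical for the scaling of the energy. Below it, Burczak, Modena and Székelyhidi [5] construct infinitely many distributional solutions for every nonzero $L^2$ datum, in a class larger than the energy class.

For the stationary $p$-Stokes system, Hölder continuity of the gradient is known in two dimensions [9]. In three dimensions one has partial regularity [8] and $L^q$ estimates in a bounded range of $q$ [7]. Boundedness of the strain has been open there; see [1] and [18, §4.1].

### New results

**Theorem A.** Assume (1.2) and one of the following:

1. $11/5<p\le2.36$;
2. $p>2.36$ and $a_0>0$.

Then for every $u_0\in H$ and $T>0$, problem (1.1) has exactly one weak solution $u$. If $\|u_0\|_2\le\kappa$, every weak solution $\tilde u$ satisfies
$$
\sup_{t\le T}\|u(t)-\tilde u(t)\|_2\le C(a,T,\kappa)\,\|u_0-\tilde u(0)\|_2 .
$$
In case 1, moreover,
$$
\int_0^T\|Du(t)\|_\infty\,dt\le C(p,c_0,c_1,\kappa)\,(T^\gamma+T),\qquad \gamma=\frac{5p-11}{5p-6}. \tag{1.3}
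$$

Thus every nondegenerate law is well posed in $L^2$ for **all $p>11/5$**. Case 1 also covers the degenerate law $S(A)=|A|^{p-2}A$, to which the uniqueness results above do not apply even for smooth data.

Let $\mathbb S$ be the space of traceless symmetric $3\times3$ matrices. Fix
$$
\alpha=\tfrac1{12},\qquad d\mu(y)=|y|^{-3-2\alpha}dy\ \text{ on }\mathbb R^3,
$$
and write $\|\cdot\|$ for the norm of $L^2(\mu;\mathbb S)$. For periodic $f$ put
$$
f^x(y)=f(x+y)-f(x),\qquad [f]=\operatorname*{ess\,sup}_x\|f^x\|.
$$
In particular, $[f]<\infty$ if $f\in C^\beta$ with $\beta>1/12$.

**Theorem B.** Assume (1.2) with $2\le p\le2.36$. Let $G\in L^2(\mathbb T^3;\mathbb S)$ with $[G]<\infty$, and let $u\in V_p$ satisfy
$$
\int (S(Du)-G):D\varphi=0\qquad\text{for all }\varphi\in V_p .
$$
Then $Du\in L^\infty$, and for every $0<R\le1$,
$$
\|Du\|_\infty^{p-1}\le C(p,c_0)\Big(R^\alpha[G]+\big(R^{-3/p}\|Du\|_p\big)^{p-1}\Big). \tag{1.4}
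$$

The number $2.36$ is not optimized. We do not treat the endpoint $p=11/5$ in Theorem A, or domains with boundary.

### Method

We start from local monotonicity with an exponential weight, as used by Brzeźniak, Liu and Zhu [2], following [13, 15, 16]. The difference of two solutions is controlled by $\exp\int\rho(v)\,dt$, where $\rho$ depends on *only one* of them. In [2], $\rho$ is dominated by the energy and its dissipation, which for (1.1) leads to $p\ge5/2$. We use the one-sidedness differently: it suffices to bound $\int\rho$ along one sequence of regular approximations.

In case 1 we take $\rho(v)=2\|Dv\|_\infty$. Local monotonicity applied to time shifts of $v$ gives time regularity in terms of $\int\rho$. Theorem B converts that regularity back into a bound on $\int\rho$. The resulting loop closes when $p>11/5$.

Theorem B uses $L^2$ estimates with a singular weight, in the spirit of Cordes [6] and Koshelev [10]. Their arguments require uniform ellipticity. We handle degeneracy by centering the weight where the strain is nearly maximal. A Hardy inequality then controls the weighted measure of the region where the viscosity is small.

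We use the periodic Sobolev and Korn inequalities without comment. All decimals are exact numbers.

## 2. Local monotonicity and regular solutions

Since $a$ is nondecreasing,
$$
\begin{aligned}(S(A)-S(B)):(A-B)&\ge\tfrac12\big(a(|A|)+a(|B|)\big)|A-B|^2\\&\ge\max\{a_0|A-B|^2,\ c|A-B|^p\}.\end{aligned} \tag{2.1}
$$
Also $|S(A)-S(B)|\le(p-1)\,a(\max\{|A|,|B|\})\,|A-B|$. Therefore
$$
|S(A)-S(B)|^2\le C(1+|A|+|B|)^{p-2}\,(S(A)-S(B)):(A-B). \tag{2.2}
$$

In this section $p\ge11/5$. A weak solution lies in $L^{5p/3}_{t,x}\subset L^{2p'}_{t,x}$. Hence $\partial_tu\in L^{p'}(0,T;V_p^*)$, $u\in C([0,T];H)$, and weak solutions are admissible test functions.

**Lemma 2.1.** Let $\rho(v)=2\|Dv\|_\infty$. If $a_0>0$, one may instead take $\rho(v)=C\|Dv\|_{3p}^{2p/(2p-1)}$. For weak solutions $u,v$, their difference $w=u-v$, and $s\le t$,
$$
\|w(t)\|_2^2+\int_s^t\!\!\int(S(Du)-S(Dv)):Dw\le\|w(s)\|_2^2\,\exp\int_s^t\rho(v). \tag{2.3}
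$$

*Proof.* Testing with $w$ gives
$$
\tfrac12\tfrac d{dt}\|w\|_2^2+\int(S(Du)-S(Dv)):Dw=-\int Dv:w\otimes w. \tag{2.4}
$$
The right side is at most $\|Dv\|_\infty\|w\|_2^2$. It is also at most $C\|Dv\|_{3p}\|w\|_2^{2-1/p}\|Dw\|_2^{1/p}$. In the second case use Young's inequality and (2.1). Now multiply by $\exp(-\int\rho(v))$ and integrate. ∎

The next lemma is essentially classical [14].

**Lemma 2.2.** Let $a_0>0$, and let $v_0\in H$ be a trigonometric polynomial with $\|v_0\|_2\le\kappa$. There is a weak solution $v$ with datum $v_0$ such that
$$
\nabla v\in L^\infty_tL^2_x\cap L^p_tL^{3p}_x,\qquad \partial_tv\in L^\infty(0,T;H)\cap L^2(0,T;V_2), \tag{2.5}
$$
$$
\int_t^T\|\nabla v\|_{3p}^p\le C(a,T,\kappa)\,t^{-2/p}\qquad(0<t\le T). \tag{2.6}
$$

*Proof.* Let $v_N$ be the Fourier–Galerkin approximations. Put $g=1+|\nabla v_N|$ and $y=1+\|\nabla v_N\|_2^2$. The energy identity bounds $\int_0^T\|g\|_p^p$. Testing with $-\Delta v_N$ gives
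$$
y'+c\,\big\|\nabla|Dv_N|^{p/2}\big\|_2^2\le C\int g^3 .
$$
Since $3\le p+4/5$, Hölder's inequality gives
$$
\int g^3\le\big(\|g\|_{3p}^p\big)^{3/5}\big(\|g\|_p^p\|g\|_2^2\big)^{2/5}.
$$
Hence $y'+c\|\nabla v_N\|_{3p}^p\le C\|g\|_p^p\,y$, and
$$
\sup_{[s,T]}y+\int_s^T\|\nabla v_N\|_{3p}^p\le C\,y(s).
$$
Taking $s=0$ gives the first bound in (2.5). Taking $s\in(0,t)$ with $\|g(s)\|_p^p\le C/t$ gives (2.6).

Lemma 2.1 also holds for Galerkin solutions. Apply it, with the second weight, to $v_N(\cdot+\tau)$ and $v_N$. Divide by $\tau^2$ and let $\tau\to0$. Since $2p/(2p-1)\le p$ and
$$
\|\partial_tv_N(0)\|_2\le\|\operatorname{div}(S(Dv_0)-v_0\otimes v_0)\|_2<\infty
$$
for large $N$, we obtain the second bound in (2.5), uniformly in $N$. By Aubin–Lions compactness and Minty's argument, a subsequence converges to a weak solution. All the bounds pass to the limit. ∎

## 3. Weighted almost-orthogonality of stress and strain

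For $\omega\in S^2$, let $P(\omega)$ be the orthogonal projection of $\mathbb S$ onto $\{\omega\otimes e+e\otimes\omega:e\perp\omega\}$. Let $\mathcal P$ be the periodic Fourier multiplier with symbol $P(k/|k|)$, and symbol $0$ at $k=0$. With $\mathbb P$ the Leray projection,
$$
\mathcal P=2\Delta^{-1}D\,\mathbb P\operatorname{div}. \tag{3.1}
$$
Thus $\mathcal PDu=Du$ for divergence-free $u$. Also $\mathcal P\Sigma=0$ exactly when $\int\Sigma:D\varphi=0$ for all smooth divergence-free $\varphi$.

### A Dirichlet form

Write $y=e^s\omega$, so that $d\mu=e^{-2\alpha s}ds\,d\omega$. The Mellin transform
$$
\mathcal Mf(\eta,\omega)=(2\pi)^{-1/2}\int_{\mathbb R}f(e^s\omega)e^{-zs}ds,\qquad z=\alpha+i\eta,
$$
is unitary from the complexification of $L^2(\mu)$ onto $L^2(d\eta\,d\omega)$. The operator
$$
\mathcal L=-\partial_s^2+2\alpha\partial_s-\Delta_{S^2}
$$
is self-adjoint in $L^2(\mu)$. On spherical harmonics of degree $\ell$, taken entrywise, its Mellin symbol is
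$$
\Lambda_\ell=\ell(\ell+1)+|z|^2 .
$$

For $0<\varepsilon\le10^{-3}$ define
$$
\mathcal R=(1+\varepsilon\mathcal L)^{-1},\qquad Q(f,g)=\varepsilon^{-1}\langle(1-\mathcal R)f,g\rangle_{L^2(\mu)},\qquad\|f\|_Q^2=Q(f,f).
$$
The symbol of $Q$ is $\phi_\ell=\Lambda_\ell/(1+\varepsilon\Lambda_\ell)$. Since $\Lambda_\ell\ge\alpha^2$, the norms $\|\cdot\|_Q$ and $\|\cdot\|$ are equivalent.

The operator $-\mathcal L$ generates a Brownian motion with constant drift on $\mathbb R\times S^2$. So $\mathcal R$ is given by a $\mu$-symmetric probability kernel, and for real $f,g$,
$$
Q(f,g)=\frac1{2\varepsilon}\iint(f(y)-f(y')):(g(y)-g(y'))\,\mathcal R(y,dy')\,\mu(dy). \tag{3.2}
$$

**Lemma 3.1.** For $f\in L^2(\mu)$ we have $\mu\{|f|\ge0.97\}^{1/2}\le6.25\,\|f\|_Q$.

*Proof.* Put $g=\mathcal Rf$. Comparing symbols,
$$
\|f\|_Q^2\ge\|\partial_sg\|^2+\varepsilon^{-1}\|f-g\|^2 .
$$
Let $N(\omega)=\int|\partial_sg|^2e^{-2\alpha s}ds$. For a.e. $\omega$, the function $g(e^s\omega)$ has a limit as $s\to-\infty$, and the limit is zero because $g\in L^2(\mu)$. By Cauchy–Schwarz,
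$$
|g(e^s\omega)|^2\le e^{2\alpha s}N(\omega)/(2\alpha).
$$
So $|g|\ge c$ is possible only where $e^{-2\alpha s}\le N(\omega)/(2\alpha c^2)$. This gives $\mu\{|g|\ge c\}\le(2\alpha c)^{-2}\|\partial_sg\|^2$. Taking $c=0.96$,
$$
\mu\{|f|\ge0.97\}\le6.25^2\|\partial_sg\|^2+10^4\|f-g\|^2\le6.25^2\|f\|_Q^2 .\qquad∎
$$

**Proposition 3.2.** One can fix $\varepsilon\in(0,10^{-3}]$ and a linear operator $K$ on the complexification of $L^2(\mu;\mathbb S)$ such that
$$
\|Kf\|_Q\le0.71\,\|f\|_Q,\qquad\|Kf\|_Q\le4\,\|f\|, \tag{3.3}
$$
and the following holds. If $E,\Sigma\in H^\alpha(\mathbb T^3;\mathbb S)$, $\mathcal PE=E$ and $\mathcal P\Sigma=0$, then
$$
Q(\Sigma^x,E^x)=Q(\Sigma^x,KE^x)\quad\text{for a.e. }x. \tag{3.4}
$$

*Proof.* **Step 1: sectors.** The group $SO(3)$ acts on $L^2(S^2;\mathbb S\otimes\mathbb C)$ by $f\mapsto Of(O^T\cdot)O^T$. Split each isotypic component into its even and odd parts under $\omega\mapsto-\omega$. Call the resulting mutually orthogonal spaces *sectors*.

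Multiplication by $P(\omega)$ commutes with rotations and with parity, so it preserves each sector. So does the projection $\Pi_\ell$ onto harmonics of degree $\ell$.

The representation $\mathbb S$ has spin $2$. By the Clebsch–Gordan rule, the component of spin $J$ contains only degrees with $|\ell-J|\le2$. Each sector $\mathcal V$ is therefore a finite-dimensional space of smooth functions, and its degrees lie in $\{n,n+2,n+4\}$ for some $n=n(\mathcal V)\ge0$.

**Step 2: an exact identity.** Let $f=\sum\hat f_ke^{ik\cdot x}$ be a trigonometric polynomial. Define a measure on $S^2$ by
$$
\nu_z^f=\sum_{k\ne0}\hat f_ke^{ik\cdot x}|k|^z\delta_{k/|k|}.
$$
We use the expansion of plane waves in spherical Bessel functions $j_\ell$, and Weber's integral
$$
\int_0^\infty(j_\ell(r)-\delta_{\ell0})\,r^{-z-1}dr=\sqrt\pi\,2^{-z-2}\,\frac{\Gamma((\ell-z)/2)}{\Gamma((\ell+3+z)/2)},\qquad0<\operatorname{Re}z<1 .
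$$
For $\ell=0$ this is the analytic continuation of the usual formula. We obtain
$$
\Pi_\ell\mathcal Mf^x(\eta)=h_\ell(z)\,\Pi_\ell\nu^f_z,\qquad h_\ell\neq0,\qquad\frac{|h_\ell|}{|h_{\ell+2}|}=\frac{|\ell+3+z|}{|\ell-z|},
$$
where $h_\ell$ is $(2\pi)^{-1/2}4\pi i^\ell$ times the integral above.

Suppose $E,\Sigma$ are trigonometric polynomials with $\mathcal PE=E$ and $\mathcal P\Sigma=0$. Then $P\nu_z^E=\nu_z^E$ and $P\nu_z^\Sigma=0$. The projection $\Pi_{\mathcal V}$ onto a sector extends to measures and commutes with $P$. Hence $\Pi_{\mathcal V}\nu_z^E\perp\Pi_{\mathcal V}\nu_z^\Sigma$, that is,
$$
\sum_\ell|h_\ell|^{-2}\big\langle\Pi_\ell\Pi_{\mathcal V}\mathcal M\Sigma^x(\eta),\,\Pi_\ell\Pi_{\mathcal V}\mathcal ME^x(\eta)\big\rangle_{L^2(S^2)}=0. \tag{3.5}
$$

Put $d_\ell=|h_\ell|^{-2}\phi_\ell^{-1}$. On the degree-$\ell$ part of $\mathcal V$, define $K$ by the Mellin multiplier
$$
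k_\ell=1-\frac{2d_\ell}{d_n+d_{n+4}} .
$$
Step 3 shows that $K$ is bounded. Then (3.5) gives (3.4) for trigonometric polynomials.

In general,
$$
\int_{\mathbb T^3}\|f^x\|^2dx=c\sum_k|k|^{2\alpha}|\hat f_k|^2. \tag{3.6}
$$
So along a subsequence the Fourier partial sums satisfy $E_N^x\to E^x$ and $\Sigma_N^x\to\Sigma^x$ in $L^2(\mu)$ for a.e. $x$. This proves (3.4).

**Step 3: size of the multiplier.** Put $b=1+2\alpha=7/6$. We have
$$
|\ell-z|^2=\Lambda_\ell-b\ell,\qquad|\ell+3+z|^2=\Lambda_{\ell+2}+b(\ell+3).
$$
Therefore
$$
\frac{d_{\ell+2}}{d_\ell}=\frac{\Lambda_\ell}{\Lambda_\ell-b\ell}\cdot\frac{\Lambda_{\ell+2}+b(\ell+3)}{\Lambda_{\ell+2}}\cdot\frac{1+\varepsilon\Lambda_{\ell+2}}{1+\varepsilon\Lambda_\ell}\ge1 .
$$
Let $\psi(r)=(r-1)/(r+1)$, $\Lambda=\Lambda_{n+4}$ and $\bar k=\psi(d_{n+4}/d_n)$. Then $|k_\ell|\le\bar k$ and $\phi_\ell\le\phi_{n+4}$. It suffices to prove
$$
\bar k\le0.71,\qquad\bar k\sqrt{\Lambda/(1+\varepsilon\Lambda)}\le4. \tag{3.7}
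$$

We have $d_{n+4}/d_n=r_0\,(1+\varepsilon\Lambda)/(1+\varepsilon\Lambda_n)$, where
$$
r_0=\frac{\Lambda_n}{\Lambda_n-bn}\cdot\frac{\Lambda_{n+2}+b(n+3)}{\Lambda_{n+2}-b(n+2)}\cdot\frac{\Lambda+b(n+5)}{\Lambda}.
$$
For $r,r'\ge1$ one has $\psi(rr')\le\psi(r)+\psi(r')$. Thus $\bar k\le\psi(r_0)+q_4$ and $\psi(r_0)\le q_1+q_2+q_3$, with
$$
q_1=\frac{bn}{2\Lambda_n-bn},\quad q_2=\frac{b(2n+5)}{2\Lambda_{n+2}+b},\quad q_3=\frac{b(n+5)}{2\Lambda+b(n+5)},\quad q_4=\frac{\varepsilon(8n+20)}{2+\varepsilon(\Lambda_n+\Lambda)} .
$$

We first show
$$
\psi(r_0)\le0.707,\qquad\psi(r_0)\sqrt\Lambda\le3.94. \tag{3.8}
$$
Regard these quantities as functions of $\xi=|z|^2>0$. For $i\le3$, the denominator of $q_i$ has the form $D_i+2\xi$ with $0\le D_i\le4(n+4)(n+5)$. Hence $q_i$ and $q_i\sqrt\Lambda$ are nonincreasing in $\xi$, and so is $r_0$. Letting $\xi\downarrow0$ gives
$$
q_1\le\frac7{12n+5},\qquad q_2\le\frac{14}{12n+30},\qquad q_3\le\frac7{12n+55},
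$$
and in this limit $\sqrt\Lambda\le n+\frac92$. There are four cases.

- If $n=0$, then $q_1=0$. So $\psi(r_0)<0.6$ and $\psi(r_0)\sqrt\Lambda<2.7$.
- If $n\ge2$, then $\psi(r_0)\le\frac7{29}+\frac{14}{54}+\frac7{79}<0.6$, and $\psi(r_0)\sqrt\Lambda\le\frac1{12}\big(7\cdot\frac{78}{29}+14\cdot\frac{78}{54}+7\big)<3.84$.
- If $n=1$ and $\xi\le1$, then $r_0\le\frac{12}5\cdot\frac{100}{51}\cdot\frac{37}{30}=\frac{296}{51}$. So $\psi(r_0)\le\frac{245}{347}<0.707$, and $\psi(r_0)\sqrt\Lambda<0.707\sqrt{31}<3.94$.
- If $n=1$ and $\xi\ge1$, evaluate the $q_i$ at $\xi=1$. This gives $\psi(r_0)\le\frac7{29}+\frac{49}{163}+\frac7{69}<0.65$ and $\psi(r_0)\sqrt\Lambda<0.65\sqrt{31}<3.7$.

This proves (3.8).

Next, $\Lambda-\Lambda_n=8n+20\le8\sqrt\Lambda$. It follows that $q_4\le\sqrt{8\varepsilon}$. Put $\theta=(1+\varepsilon\Lambda)^{-1}$. As $\Lambda\to\infty$, uniformly in $n$ and $\varepsilon$,
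$$
(q_1+q_2+q_3)\sqrt\Lambda\le2b+o(1),\qquad q_4\sqrt\Lambda\le(4+o(1))(1-\theta).
$$
Since $(1-\theta)\sqrt\theta\le2/(3\sqrt3)$,
$$
\bar k\sqrt{\Lambda\theta}\le\frac73+\frac8{3\sqrt3}+o(1)\le3.88+o(1).
$$
So the second bound in (3.7) holds for $\Lambda\ge\Lambda_*$, with $\Lambda_*$ independent of $\varepsilon$.

Finally fix $\varepsilon\le10^{-3}$ with $\sqrt{8\varepsilon}\le0.003$ and $\sqrt{8\varepsilon\Lambda_*}\le0.06$. Then (3.8) gives the remaining cases of (3.7). ∎

## 4. Bounded strain for the stationary system

**Proposition 4.1.** Let $a>0$ be locally Lipschitz on $(0,\infty)$, with $0\le sa'\le0.36\,a$ a.e. and $a=1$ on $[1,\infty)$. Put $S(A)=a(|A|)A$. Suppose $E,G\in H^\alpha(\mathbb T^3;\mathbb S)$, $\mathcal PE=E$ and $\mathcal P(S(E)-G)=0$. Then, with an absolute constant $C$,
$$
\|E^x\|\le C\|G^x\|\qquad\text{for a.e. $x$ with }|E(x)|\ge0.999 .
$$

*Proof.* Split $A=U(A)+Z(A)$, where
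$$
U(A)=\min\big\{1,\sqrt{a(|A|)/0.36}\big\}\,A .
$$
The maps $S,U,Z$ are globally Lipschitz.

**Step 1: a two-point inequality.** We claim that for all $A,B\in\mathbb S$,
$$
0.6\,|S(A)-S(B)|^2+0.248\,|U(A)-U(B)|^2\le(S(A)-S(B)):(A-B). \tag{4.1}
$$
For a.e. radius $s=|A|$, the derivatives $S'(A)$ and $U'(A)$ are symmetric and have the common eigenspaces $\mathbb RA$ and $A^\perp$. Put $g=sa'/a$ on the first and $g=0$ on the second, so that $0\le g\le0.36$. The eigenvalue of $S'$ is $\sigma=a(1+g)$. Let $\upsilon$ be the corresponding eigenvalue of $U'$. We check that
$$
0.6\,\sigma+0.248\,\upsilon^2/\sigma\le1 .
$$

If $a\ge0.36$, then $\upsilon=1$ for a.e. such radius, and $\sigma\in[0.36,1.36]$. The left side is convex in $\sigma$, and its values at the two endpoints are below $0.91$ and $0.9984$.

If $a<0.36$, then $\upsilon=\sqrt{a/0.36}\,(1+g/2)$. The left side is at most
$$
0.6\cdot0.36\cdot1.36+\frac{0.248\cdot1.18^2}{0.36\cdot1.36}<0.9991 .
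$$

Thus $0.6|S'e|^2+0.248|U'e|^2\le e:S'e$. A nontrivial segment meets the exceptional radii in a null set. Take $e=A-B$, integrate along the segment from $B$ to $A$, and apply Jensen's inequality. This proves (4.1).

**Step 2: the remainder.** For $s\le1$ we have $a(s)\ge s^{0.36}$. If $Z(A)\ne0$, then $a(|A|)<0.36$, so
$$
|A|<m:=0.36^{1/0.36}<0.059,\qquad|S(A)|<0.022 .
$$
Moreover,
$$
|Z(A)|\le m\max_{0\le r\le1}r(1-r^{0.18})=m\cdot\frac{0.18}{1.18}\cdot1.18^{-1/0.18}<0.061\,m<0.0036 .
$$

Fix $x$ with $|E(x)|\ge0.999$ such that $E^x,G^x\in L^2(\mu)$ and (3.4) holds for $\Sigma=S(E)-G$. Write $S^x=(S(E))^x$, and likewise $U^x$ and $Z^x$. Put
$$
X=\|S^x\|_Q,\qquad Y=\|U^x\|_Q .
$$
We have $Z(E(x))=0$ and $|S(E(x))|\ge0.999^{1.36}>0.998$. So $Z^x$ vanishes outside $\{|S^x|\ge0.97\}$. By Lemma 3.1,
$$
\|Z^x\|\le0.0036\cdot6.25\,X=0.0225\,X. \tag{4.2}
$$

**Step 3: absorption.** By (3.2), (4.1), Proposition 3.2 and (4.2),
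$$
\begin{aligned}
0.6X^2+0.248Y^2&\le Q(S^x,E^x)\\
&=Q(S^x,KU^x)+Q(S^x,KZ^x)+Q(G^x,(1-K)E^x)\\
&\le0.71\,XY+0.09\,X^2+2\|G^x\|_Q\|E^x\|_Q .
\end{aligned}
$$
The form $0.51X^2-0.71XY+0.248Y^2$ is positive definite, because
$$
4\cdot0.51\cdot0.248=0.50592>0.5041=0.71^2 .
$$
By (4.2) and the equivalence of norms, $\|E^x\|_Q\le C(X+Y)$. Hence $\|E^x\|_Q\le C\|G^x\|_Q$. ∎

**Proof of Theorem B.** Suppose first that $a_0>0$. For $L>0$, let $u_L\in V_2$ solve the same problem with viscosity $a(\min\{s,L\})$. This problem is Lipschitz and strongly monotone, so $u_L$ exists and is unique.

Put $E_L=Du_L$. By (2.1) and translation invariance,
$$
a_0\|E_L\|_2\le\|G\|_2,\qquad a_0\|E_L(\cdot+h)-E_L\|_2\le\|G(\cdot+h)-G\|_2 .
$$
By (3.6), $G$ and hence $E_L$ belong to $H^\alpha$.

Apply Proposition 4.1 to $E_L/L$ and $G/(La(L))$, with viscosity $a(L\min\{s,1\})/a(L)$. It gives $a(L)\|E_L^x\|\le C[G]$ for a.e. $x$ with $|E_L(x)|\ge0.999L$. Now average $|E_L(x)|\le|E_L^x(y)|+|E_L(x+y)|$ over $|y|<R$. For these $x$, and for $q\ge2$ and $R\le1$, we get
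$$
0.999L\le CR^\alpha\frac{[G]}{a(L)}+CR^{-3/q}\|E_L\|_q. \tag{4.3}
$$

With $R=1$ and $q=2$, the right side is bounded independently of $L$. So $|E_L|\le L$ a.e. when $L$ is large. Then $u_L$ solves the original problem, and $u_L=u$ by (2.1). Thus $Du$ is bounded.

If $Du\neq0$, take $L=\|Du\|_\infty$. Again $u_L=u$, and the set $\{|Du|\ge0.999L\}$ has positive measure. Inequality (4.3) with $q=p$, together with $a(L)\ge c_0L^{p-2}$, gives (1.4). The constant does not depend on $a_0$.

If $a_0=0$, let $u_n\in V_p$ solve the problem with viscosity $a+1/n$. By (2.1),
$$
c\|Du-Du_n\|_p^p\le\frac1n\int Du_n:(Du-Du_n)\le\frac1{4n}\|Du\|_2^2 .
$$
So (1.4) passes from $u_n$ to $u$. ∎

## 5. The maximal strain is integrable in time

**Proposition 5.1.** Let $11/5<p\le2.36$, and let $v$ be a weak solution satisfying (2.5) with $\|v(0)\|_2\le\kappa$. Then $v$ satisfies (1.3). The constant depends neither on $a_0$ nor on the norms in (2.5).

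*Proof.* Write
$$
E=Dv,\qquad S=S(E),\qquad G=\mathcal PS,\qquad M(t)=\|E(t)\|_\infty .
$$
By (2.5), $E\in L^{p+4/3}_{t,x}$, so $S\in L^2_{t,x}$. Since $(v\cdot\nabla)v=2Ev-\frac12\nabla|v|^2$, equations (1.1) and (3.1) give
$$
G=2\Delta^{-1}D\,\partial_tv+4\Delta^{-1}D\,\mathbb P(Ev). \tag{5.1}
$$
For a.e. $t$, the field $v(t)$ solves the stationary problem of Theorem B with right side $G(t)$.

Let $G_\lambda$, $\lambda=1,2,4,\dots$, be the Littlewood–Paley pieces of $G$. Since $|G_\lambda^x(y)|\le C\min\{1,\lambda|y|\}\|G_\lambda\|_\infty$,
$$
[G]\le C\sum_\lambda\lambda^\alpha\|G_\lambda\|_\infty. \tag{5.2}
$$
We use Bernstein's inequality in the following form. A smooth homogeneous multiplier of degree $j$, localized at frequency $\lambda$, maps $L^q$ to $L^\infty$ with norm at most $C\lambda^{j+3/q}$.

**Step 1: $M$ is integrable.** By (5.1),
$$
\|G_\lambda\|_\infty\le C\lambda^{-1/2}\big(\|\partial_tv\|_6+\|Ev\|_6\big),
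$$
and $\|Ev\|_6\le C\|\nabla v\|_{3p}^2$. Hence $[G]\in L^1(0,T)$ by (2.5) and (5.2). Theorem B with $R=1$ gives $M\in L^1(0,T)$.

In Steps 2 and 3 we fix $T_1\le\min\{1,T\}$ such that
$$
\int_0^{T_1}M\le1. \tag{5.3}
$$
Constants now depend only on $p,c_0,c_1,\kappa$.

**Step 2: time regularity.** Put $y=\|\partial_tv\|_2$. Apply Lemma 2.1 to $v(\cdot-\tau)$ and $v$, and let $\tau\to0$. By (5.3),
$$
y(t)\le e\,y(s)\quad\text{for a.e. }0<s<t<T_1. \tag{5.4}
$$

Let $\Phi=\int_{\mathbb T^3}\int_0^{|E|}ra(r)\,dr\,dx$. Then $\Phi\ge c\|E\|_p^p$, and $\int_0^{T_1}\Phi\le\kappa^2/4$ by the energy equality. Since $S$ and $\partial_tE$ lie in $L^2_{t,x}$, the function $\Phi$ is absolutely continuous and we may test with $\partial_tv$:
$$
y^2+\Phi'=-2\int(Ev)\cdot\partial_tv\le2\kappa My .
$$
Let $Y=\operatorname{ess\,sup}_{s<T_1}sy(s)$, which is finite by (2.5). Multiply by $s$, integrate, and use (5.3) and (5.4). For a.e. $t<T_1$,
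$$
\frac{t^2y(t)^2}{2e^2}+t\Phi(t)\le\int_0^tsy(s)^2ds+t\Phi(t)\le\frac{\kappa^2}4+2\kappa Y .
$$
Thus $Y\le C$, and
$$
y(t)\le Ct^{-1},\qquad\|1+|E(t)|\|_p\le Ct^{-1/p},\qquad\|S(t)\|_{p'}\le Ct^{-1/p'}. \tag{5.5}
$$

Fix $t\le T_1$, and let $\langle\cdot\rangle$ denote the time average over $[t/2,t]$. For $0<\tau\le t/4$ put $\delta_\tau f(s)=f(s)-f(s-\tau)$. By (5.5), $\|\delta_\tau v(t/2)\|_2\le C\tau/t$. Lemma 2.1 therefore gives
$$
\Big\langle\int\delta_\tau S:\delta_\tau E\Big\rangle\le C(\tau/t)^2\,t^{-1}.
$$
With (2.1), (2.2), (5.5) and Hölder's inequality, this yields
$$
\big\langle\|\delta_\tau E\|_p\big\rangle\le C(\tau/t)^{2/p}\,t^{-1/p},\qquad\big\langle\|\delta_\tau S\|_{p'}\big\rangle\le C(\tau/t)\,t^{-1/p'}. \tag{5.6}
$$

**Step 3: space regularity of $G$.** Define the natural length and strain scales at time $t$ by
$$
R=t^{2/(5p-6)}\le1,\qquad M_0=t^{-5/(5p-6)} .
$$
They satisfy
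$$
t^{-1}=M_0^pR^3,\qquad R^2/t=M_0^{p-2},\qquad M_0R^{5/2}=1. \tag{5.7}
$$
Sobolev's inequality on cubes of side comparable to $R$ gives, for a.e. $s\in[t/4,t]$,
$$
\|v(s)\|_6\le C\big(R^{3/2-3/p}\|\nabla v(s)\|_p+R^{-1}\|v(s)\|_2\big)\le CR^{-1}. \tag{5.8}
$$

Put $N=\lambda R$. If $N\le2$, then (5.5) and (5.7) give
$$
\big\langle\|G_\lambda\|_\infty\big\rangle\le C\lambda^{3/p'}t^{-1/p'}=CM_0^{p-1}N^{3/p'} .
$$

If $N>2$, take $\tau=t/N^2$. Averaging (5.1) over $[s-\tau,s]$ gives
$$
G(s)=\frac1\tau\int_0^\tau\mathcal P\delta_hS(s)\,dh+\frac2\tau\Delta^{-1}\delta_\tau E(s)+\frac4\tau\int_0^\tau\Delta^{-1}D\,\mathbb P(Ev)(s-h)\,dh .
$$
Apply Bernstein's inequality to the three terms with $q=p'$, $q=p$ and $q=6$. Use (5.6) for the first two terms. For the third use $\|Ev\|_6\le M\|v\|_6$, (5.8) and (5.3). With (5.7) we obtain
$$
\begin{aligned}
\big\langle\|G_\lambda\|_\infty\big\rangle&\le C\Big(\lambda^{3/p'}N^{-2}t^{-1/p'}+\lambda^{3/p-2}\tau^{-1}N^{-4/p}t^{-1/p}+\lambda^{-1/2}R^{-1}t^{-1}\Big)\\
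&=CM_0^{p-1}\big(N^{1-3/p}+N^{-1/p}+N^{-1/2}\big)\\
&\le CM_0^{p-1}N^{-1/4}.
\end{aligned}
$$

Since $\alpha<1/4$, summing in (5.2) gives $R^\alpha\langle[G]\rangle\le CM_0^{p-1}$. Also $R^{-3/p}\|E\|_p\le CM_0$ a.e. on $[t/2,t]$. Theorem B now yields $\langle M^{p-1}\rangle\le CM_0^{p-1}$. Hence
$$
\int_{t/2}^tM\le C\,tM_0=Ct^\gamma .
$$

**Step 4: closing the estimate.** Since $p>11/5$, we have $\gamma>0$. Summing over $t=2^{-j}T_1$ shows that (5.3) implies
$$
\int_0^{T_1}M\le C_*T_1^\gamma .
$$
Choose $T_0\in(0,1]$ with $C_*T_0^\gamma\le1/2$. By Step 1 the function $t\mapsto\int_0^tM$ is continuous. It therefore cannot reach the value $1$ on $[0,\min\{T_0,T\}]$. So $\int_0^tM\le C_*t^\gamma$ on this interval.

The bound $\|v\|_2\le\kappa$ and the properties (2.5) persist at later times. Repeating the argument on successive intervals of length $T_0$ proves (1.3). ∎

## 6. Proof of Theorem A

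Existence of a weak solution is classical for $p\ge11/5$ [11, 12]. Let $v_{0,n}$ be the Fourier partial sums of $u_0$. Then $\|v_{0,n}\|_2\le\kappa$ and $v_{0,n}\to u_0$ in $H$. We construct approximations $v_n$ with
$$
\sup_n\int_0^T\rho(v_n)\,dt\le C(a,T,\kappa). \tag{6.1}
$$

**Case 1.** Put $\epsilon_n=1/n$. Let $v_n$ be the solution of Lemma 2.2 with viscosity $a+\epsilon_n$ and datum $v_{0,n}$. These viscosities satisfy (1.2) with uniform constants. Proposition 5.1 gives (6.1) for $\rho(v)=2\|Dv\|_\infty$.

**Case 2.** Put $\epsilon_n=0$. Let $v_n$ be the solution of Lemma 2.2 with viscosity $a$ and datum $v_{0,n}$. Take $\rho(v)=C\|Dv\|_{3p}^{2p/(2p-1)}$. By (2.6) and Hölder's inequality,
$$
\int_{t/2}^t\rho(v_n)\le C\,t^{\,1-\frac2{2p-1}\left(1+\frac2p\right)}=C\,t^{\frac{2p^2-3p-4}{p(2p-1)}} .
$$
The exponent is positive for $p>(3+\sqrt{41})/4$, and this number is less than $2.36$. Summing over dyadic intervals gives (6.1).

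**Conclusion.** Let $u$ be *any* weak solution with datum $u_0$, and put $w_n=u-v_n$. Identity (2.4) holds for $w_n$, with the following additional term on the right:
$$
\epsilon_n\int Dv_n:Dw_n=\epsilon_n\int(Du-Dw_n):Dw_n\le\frac{\epsilon_n}4\|Du\|_2^2 .
$$
The proof of Lemma 2.1 and (6.1) give
$$
\sup_{t\le T}\|w_n(t)\|_2^2\le\Big(\|u_0-v_{0,n}\|_2^2+\frac{\epsilon_n}2\int_0^T\|Du\|_2^2\Big)\exp\int_0^T\rho(v_n)\ \longrightarrow\ 0 .
$$
The sequence $v_n$ was chosen independently of $u$. Hence the weak solution is unique.

Both weights $\rho$ are lower semicontinuous on $H$. By Fatou's lemma, $u$ satisfies the bound in (6.1), and in case 1 it satisfies (1.3). Lemma 2.1 with the weight $\rho(u)$ then gives the Lipschitz dependence on the initial datum. ∎
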